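# A Strongly Polynomial Combinatorial Algorithm for Nash Bargaining and Eisenberg–Gale Markets on Networks with Gains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show how to maximize a weighted Nash product exactly over the flows of a network with gains. The algorithm uses $O(n^5\log n)$ arithmetic operations on numbers of polynomial size, where $n$ counts the nodes and the capacitated arcs. This gives strongly polynomial algorithms for the Arrow–Debreu Nash bargaining game, for Fisher markets with utility limits, and for Nash welfare under separable piecewise-linear concave utilities. It answers a question of Végh. The algorithm combines the price adjustment with balanced flows on forests, due to Duan, Garg, and Mehlhorn, with a new step that skips idle scales while keeping all hard requirements satisfied.

## 1 Introduction

Nash [12] proposed his solution of the bargaining problem in 1950. Each party has a fallback utility, and the solution maximizes the product of the gains over these fallbacks. In 1959, Eisenberg and Gale [7] found that the equilibrium of a linear Fisher market maximizes a product of the same kind, with the budgets as exponents.

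We give a strongly polynomial algorithm for maximizing such a product when the feasible outcomes are the flows of a network with gains. For a bargaining game with linear utilities, or a Fisher market with utility limits, it uses $O(n^5\log n)$ arithmetic operations, where $n$ is the number of agents and goods. As far as we know, the operation counts of all earlier algorithms for these problems depend on the bit length of the input.

The model is the following. We have a directed graph $(V,E)$ without loops or parallel arcs, whose nodes stand for goods. An arc $(v,u)$ converts one unit of $v$ into $\gamma_{vu}>0$ units of $u$. We assume that there is no cycle whose gains multiply to more than one. Node $v$ has a *budget* $m_v\ge0$ and a *supply* $a_v$ of either sign. A negative supply is a hard requirement. The nodes with positive budget are the *buyers*. A flow $x\ge0$ leaves the amount
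$$z_v(x)=a_v+\sum_{(u,v)\in E}\gamma_{uv}x_{uv}-\sum_{(v,u)\in E}x_{vu}$$
at node $v$. The task is to
$$\text{maximize}\ \sum_{v:\,m_v>0}m_v\log z_v(x)\quad\text{subject to}\quad x\ge0,\ \ z(x)\ge0. \tag{1}$$
An instance is *solvable* if some feasible flow leaves a positive amount at every buyer. An *equilibrium* consists of a feasible flow $x$ and prices $p\ge0$ such that

- no conversion makes a profit: $p_v\ge\gamma_{vu}p_u$ for all arcs $(v,u)$;
- no conversion in use makes a loss: $x_{vu}>0$ implies $p_v=\gamma_{vu}p_u$;
- each budget buys exactly what is left at its node: $p_vz_v(x)=m_v$ for all $v$.

The equilibrium flows are the optimal solutions of (1). Section 8 shows that negative supplies can express arc capacities, fallback utilities, and utility limits.

Combinatorial polynomial algorithms for such programs begin with Devanur, Papadimitriou, Saberi, and Vazirani [4], who introduced balanced flows to solve the linear Fisher market. Orlin [15] gave a strongly polynomial algorithm for that market, and Jain and Vazirani [11] gave such algorithms for several markets on networks without gains. Weakly polynomial algorithms were found by Vazirani [16] for the Arrow–Debreu Nash bargaining game, by Goel and Vazirani [10] for piecewise-linear utilities, and by Bei, Garg, Hoefer, and Mehlhorn [1] for utility limits; see also [2]. Végh [17] gave a weakly polynomial algorithm for concave generalized flows, a class that contains (1). He asked for a strongly polynomial algorithm for a subclass covering the market and bargaining applications.

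With a single buyer, (1) is the maximum generalized flow problem. Strongly polynomial algorithms for it are due to Végh [19] and to Olver and Végh [13]. The latter needs $O(n^5)$ operations on dense networks, and we claim no improvement in this special case. The later strongly polynomial results for minimum-cost generalized flows [3] and for general linear programs (announced by OpenAI in 2026; see the account in [20]) concern linear objectives. Végh's framework [18] handles convex objectives in networks without gains. We use none of these algorithms.

Our starting point is the algorithm of Duan, Garg, and Mehlhorn [5] for the linear exchange market, which refines [6]. It multiplies the prices and money flows around the agents of high surplus by a common factor, rebalances, and measures progress by the 2-norm of the surplus vector. Rebalancing is cheap because the flow lives on a forest. We carry this mechanism over to networks with gains, with falling prices as in [1], and add three ingredients.

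- Every node receives an extra budget $\Delta$, which we drive towards zero. Every intermediate state is then an exact equilibrium for nearby positive budgets. This lets us contract arcs of large flow, as Orlin [14] does for minimum-cost flows.
- A *jump* lowers $\Delta$ to the next scale at which something can happen. Steps with this purpose appear in [15, 18], and Garg and Végh [9] combine one with the price adjustment of [6]. They discard the small flows, which here may be needed for hard requirements. Our jump splits the network into two parts. One is rebuilt from an explicit formula. The other is self-sufficient and is rescaled together with its flow.
- The ratio of a price to $\Delta$ never falls by more than a factor of two. This bounds the number of jumps by $O(n)$. The argument is related to the growth of relabelled demands in [19, 13].

Section 2 collects the basic facts, and Section 3 states the algorithm. Sections 4 and 5 bound the number of rounds and phases, and Section 6 bounds the cost of a phase. Section 7 treats general instances and the size of the numbers. Section 8 gives the applications.

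## 2 Preliminaries

We write $|r|$ and $\|r\|$ for the 1-norm and the 2-norm of a vector, and $r(X)$ for $\sum_{v\in X}r_v$. Let $\Gamma(u,v)$ be the largest product of gains along a path from $u$ to $v$. We have $\Gamma(v,v)=1$, and we set $\Gamma(u,v)=0$ if there is no path. The Floyd–Warshall algorithm computes $\Gamma$ with $O(n^3)$ operations.

A price vector $p\ge 0$ is *valid* if $p_v\ge\gamma_{vu}p_u$ for all arcs. The arcs where equality holds are its *equality arcs*. Valid prices satisfy $p_u\ge\Gamma(u,v)p_v$, with equality if a path of equality arcs leads from $u$ to $v$.

Let $p$ be valid, and let $X$ be a set of nodes that receives no flow from outside under $x$. Summing the definition of $z$ gives
$$\sum_{v\in X}p_vz_v(x)\le\sum_{v\in X}a_vp_v-\sum_{v\in X,\,u\notin X}p_vx_{vu}. \tag{2}$$
Equality holds if $x$ uses only equality arcs.

**Lemma 1.** *Every equilibrium flow is optimal for (1). A solvable instance has an optimal flow, and every optimal flow is part of an equilibrium. The amounts left at the buyers are the same in all optimal flows.*

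*Proof.* Let $(x,p)$ be an equilibrium and $x'$ a feasible flow. By (2),
$$\sum_{v:\,m_v>0}m_v\frac{z_v(x')}{z_v(x)}\le\sum_vp_vz_v(x')\le\sum_va_vp_v=m(V).$$
Optimality of $x$ follows from $\log y\le y-1$.

The vector $p_v=\max_u\Gamma(v,u)$ is valid and positive. So by (2), the feasible vectors $z(x)$ form a bounded polyhedron, and a solvable instance has an optimum. The constraints are linear, hence Karush–Kuhn–Tucker multipliers exist at every optimum. Take $p_v=m_v/z_v$ for the buyers, and take the multiplier of $z_v\ge0$ for the other nodes. These are equilibrium prices. The last claim follows from strict concavity. ∎

Until Section 7, all budgets and prices are positive, and we measure flows in money: $f_{vu}=p_vx_{vu}$. A *pair* $(p,f)$ consists of valid positive prices and a money flow $f\ge0$ on their equality arcs. The *holding* of $v$ is
$$g_v=p_vz_v=a_vp_v+\sum_uf_{uv}-\sum_uf_{vu}.$$
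Its *surplus* with respect to budgets $w$ is $r_v=g_v-w_v$. The pair is *feasible for $w$* if $r\ge0$, and it is an equilibrium for $w$ if $r=0$. Pushing money around undirected cycles makes the support of $f$ a forest without changing any holding. This takes $O(n^3)$ operations.

**Lemma 2.** *Let $(p,f)$ and $(p',f')$ be equilibria for positive budgets $w$ and $w'$.*

*(a) If $w'\ge\theta w$, then $p'\ge\theta p$. In particular, equilibrium prices are unique.*

*(b) Every arc $e$ with $f_e>|w-w'|$ is an equality arc of $p'$.*

*Proof.* Let $\rho_v=p'_v/p_v$. An equality arc $(v,u)$ of $p$ has $\rho_v\ge\rho_u$, and an equality arc of $p'$ has $\rho_v\le\rho_u$. Fix $\lambda$, and let $T=\{v:\rho_v\le\lambda\}$ and $S=V\setminus T$. Then $f$ sends nothing from $T$ to $S$, and $f'$ sends nothing from $S$ to $T$. Write $f(S,T)$ for the flow of $f$ from $S$ to $T$.

Apply (2) to the set $T$, the primed flow, and the prices $p$. This gives
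$$\sum_{v\in T}\frac{w'_v}{\rho_v}\le\sum_{v\in T}a_vp_v=w(T)-f(S,T). \tag{3}$$
Apply it to the set $S$, the unprimed flow, and the prices $p'$. This gives
$$\sum_{v\in S}\rho_vw_v+\sum_{v\in S,\,u\in T}\rho_vf_{vu}\le\sum_{v\in S}a_vp'_v\le w'(S). \tag{4}$$

For (a), take $\lambda=\min_v\rho_v$. Then (3) gives $\theta w(T)/\lambda\le w(T)$, so $\lambda\ge\theta$.

For (b), suppose that $e=(v,u)$ carries flow in $f$ and is not an equality arc of $p'$. Then $\rho_v>\rho_u$. Take $\lambda=\rho_u$. If $\lambda\le1$, then (3) gives $f_e\le w(T)-w'(T)$. If $\lambda>1$, then (4) gives $f_e\le w'(S)-w(S)$. ∎

Let $F$ be a set of equality arcs that forms a forest when directions are ignored. A money flow on $F$ is *balanced* if it minimizes $\|r\|$ among all such flows. By convexity, this is equivalent to
$$r_v\le r_u\ \text{ for all }(v,u)\in F,\qquad\text{with equality if }f_{vu}>0. \tag{5}$$

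**Lemma 3.** *If some flow on $F$ is feasible for $w$, then so is every balanced flow on $F$.*

*Proof.* Let $X$ be the set of nodes with negative surplus in a balanced flow. By (5), no arc of $F$ enters $X$ and no flow leaves $X$. Thus no flow on $F$ gives $X$ a larger total surplus, and so $X$ is empty. ∎

**Contraction:** To contract an arc $(v,u)$ of gain $\gamma$, we merge $v$ into $u$. The merged node has supply $a_u+\gamma a_v$ and the sum of the two budgets. The gains of the arcs into $v$ are multiplied by $\gamma$, and those of the arcs out of $v$ are divided by $\gamma$. We delete loops, and among parallel arcs we keep one of largest gain.

A pair in which $(v,u)$ is an equality arc induces a pair of the contracted network. The merged node has price $p_u$ and holding $g_u+g_v$, and all other prices and holdings are unchanged. In particular, an equilibrium in which $(v,u)$ is an equality arc induces an equilibrium.

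## 3 The Algorithm

Call an instance with $n\ge2$ nodes *normal* if all budgets are positive and it has a node $s$ with these properties:

- no arc enters $s$, and $s$ has an arc of gain one to every other node;
- $a_s=4nb$, where $b=1+\sum_{v\ne s}|a_v|$.

A normal instance is solvable, whatever its budgets. Section 7 reduces the general problem to this case.

Throughout, $n$ is the number of nodes before any contraction. We use the constants
$$K=2n^2,\qquad C=8nK,\qquad N=8CK.$$
For a node $v$ of the current network, let $k_v$ be the number of original nodes merged into it. The algorithm works with the budgets
$$w^\Delta_v=m_v+k_v\Delta .$$
It is listed in Figure 1. Whenever it constructs a new pair, it makes the support a forest.

```
Part A: Construct Δ and a pair (p,f) feasible for w^Δ (Lemma 4).
  Repeat
     Replace f by a balanced flow on its support.
     While some surplus with respect to w^Δ exceeds Δ,
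         perform a phase.
     Contract every arc e with f_e > 2nΔ.            (checkpoint)
     Compute the critical value κ. If κ = 0, leave the loop.
     If 8nκ ≤ Δ, replace (p,f) as in Lemma 6.        (jump)
     Set Δ to min(Δ,κ)/N.
Part B: Set p_v = m_v/a_v for all current nodes. Undo the
  contractions, making each contracted arc an equality arc.
  Find a money flow with zero surpluses by a maximum flow.
```
*Figure 1: The algorithm for normal instances.*

**Lemma 4.** *With $O(n^3)$ operations we can find a number $\Delta>0$ and a pair that is feasible for $w^\Delta$ and has $|r|\le(4n+1)\Delta$.*

*Proof.* Let $\Delta=b\,m(V)$ and $p_v=m(V)/\Gamma(s,v)$. These prices are valid, and every node is reached from $s$ along equality arcs. We have $m_v\le\Delta$ for all $v$, $|a_v|p_v\le\Delta$ for $v\ne s$, and $a_sp_s=4n\Delta$. Send $3\Delta$ from $s$ to each other node. Then every holding is at least $2\Delta\ge m_v+\Delta$. The holdings sum to $\sum_va_vp_v\le(4n+1)\Delta$. ∎

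A *phase* starts with a feasible pair whose flow is balanced. The connected components of the support of $f$, including isolated nodes, are the *blocks*. By (5), the surplus is constant on each block. Let $S$ be a block of maximum surplus. We multiply the prices in $S$ and the flows inside $S$ by a common factor $\xi\le1$. The surplus of each $v\in S$ becomes
$$\xi r_v-(1-\xi)w_v ,$$
which is the rule for the type 2 buyers of [5]. We lower $\xi$ from one until one of two events occurs, possibly at once.

1. Some node of $S$ has surplus zero. Then the price adjustment ends.
2. Some arc leaving $S$ is an equality arc. Then we call one such arc a *link*, add the block of its head to $S$, and continue with the larger set.

The first event takes precedence. Since $w>0$, an event occurs at a positive $\xi$. The prices stay valid and the surpluses stay nonnegative. The support arcs and the links are equality arcs at the end. They form a forest, because each link attaches a new block. The phase concludes by computing a balanced flow on this forest, which is feasible by Lemma 3.

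A *checkpoint* is the moment after the contractions in Figure 1.

**Lemma 5.** *At a checkpoint, every node $v$ satisfies:*

*(a) $m_v+k_v\Delta\le g_v\le m_v+2k_v\Delta$;*

*(b) $|a_vp_v-m_v|\le K\Delta$;*

*(c) $v$ is reached along equality arcs from a node $y$ with $a_yp_y\ge m_y+\Delta$.*

*Proof.* Statement (a) holds when the phases end, and contraction preserves it. At most $n-1$ arcs carry flow, each at most $2n\Delta$. Together with (a), this gives (b).

For (c), let $X$ be the set of nodes from which $v$ is reached along equality arcs, including $v$ itself. No flow enters $X$. Hence $\sum_{y\in X}a_yp_y\ge g(X)\ge\sum_{y\in X}(m_y+\Delta)$. ∎

At a checkpoint, a node is *large* if $m_v\ge2K\Delta$, and *small* otherwise. By Lemma 5(b), a large node satisfies
$$m_v/2\le a_vp_v\le3m_v/2, \tag{6}$$
so its supply is positive. Let $A$ consist of the large nodes and all nodes reached from them along equality arcs. Let $Z$ be the set of remaining nodes. No equality arc enters $Z$, and all its nodes are small.

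We need two kinds of thresholds. Both depend only on the current network, and not on $p$ or $\Delta$. First, let $\kappa_0$ be the least number $t\ge0$ such that
$$\frac{m_u+t}{a_u}\ge\Gamma(u,v)\,\frac{m_v-t}{a_v}\qquad\text{for all $u,v$ with }a_u,a_v>0. \tag{7}$$
Second, for a node $v$ with $a_v<0$, let
$$\tau_v=\min\left\{\frac{|a_v|\,m_u}{a_u\Gamma(u,v)}\ :\ a_u\Gamma(u,v)\ge C|a_v|\right\},$$
where the minimum of the empty set is $\infty$. This is the cost of buying the requirement of $v$ from a node $u$ with ample supply, at the price $m_u/a_u$. The *critical value* is
$$\kappa=\max\big(\{\kappa_0\}\cup\{m_v: v\text{ small}\}\cup\{\tau_v: v\in A,\ a_v<0\}\big).$$
If $\kappa$ is far below $\Delta$, the following lemma skips the scales in between.

**Lemma 6.** *Suppose that $0<8n\kappa\le\Delta$ at a checkpoint, and let $\Delta'=\kappa/N$. With $O(n^3)$ operations we can find a pair that is feasible for $w^{\Delta'}$ and has total surplus at most $8n^2K\kappa$.*

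*Proof.* Let $t=8n\kappa$ and $\theta=t/\Delta\le1$. Define
$$q_v=\begin{cases}\theta p_v&\text{if }v\in Z,\\ (m_v+Kt)/a_v&\text{if }v\in A\text{ and }a_v>0,\\ \infty&\text{otherwise,}\end{cases}\qquad p'_v=\min_{u:\,\Gamma(u,v)>0}\frac{q_u}{\Gamma(u,v)}.$$
Every node of $A$ is reached from a large node, so $p'$ is finite. It is valid by construction, and $p'\le q$.

Lemma 5(b) gives $\theta a_vp_v\le m_v+Kt$ for all $v$. This has two consequences. First, $q\ge\theta p$. Since $\theta p$ is valid, we get $p'\ge\theta p$, with equality on $Z$. Second,
$$a_vp'_v\le m_v+Kt\qquad\text{for all }v. \tag{8}$$
Summing (8) bounds the total surplus by $nKt=8n^2K\kappa$.

Call $u$ a *root* if $p'_u=q_u$. All nodes of $Z$ are roots. If $u$ attains the minimum in the definition of $p'_v$, then $p'_u\ge\Gamma(u,v)p'_v=q_u$. So $u$ is a root, and a path of largest gain from $u$ to $v$ consists of equality arcs of $p'$. We call one such $u$ the root of $v$.

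We claim that every non-root $v$ satisfies
$$m_v-a_vp'_v\le3\kappa. \tag{9}$$

*Case $a_v=0$.* The node is small, so $m_v\le\kappa$.

*Case $a_v<0$.* The node is small and lies in $A$, so $m_v\le\kappa$ and $\tau_v\le\kappa$. Let $u$ attain $\tau_v$. By validity and (8),
$$|a_v|p'_v\le\frac{|a_v|(m_u+Kt)}{a_u\Gamma(u,v)}\le\tau_v+\frac{Kt}{C}\le2\kappa .$$

*Case $a_v>0$.* We find a node $y$ with $a_yp'_y\ge m_y+\kappa$ from which $v$ is reached along equality arcs of $p'$. Let $u$ be the root of $v$. If $u\in A$, take $y=u$. If $u\in Z$, take the node $y$ that Lemma 5(c) provides for $u$. Its path to $u$ lies in $Z$, so this path consists of equality arcs of $p'$. Moreover, $a_yp'_y\ge\theta\Delta=t\ge m_y+\kappa$, because $y$ is small. In both cases, (7) and $\kappa\ge\kappa_0$ give
$$p'_v=\frac{p'_y}{\Gamma(y,v)}\ge\frac{m_y+\kappa}{a_y\Gamma(y,v)}\ge\frac{m_v-\kappa}{a_v}.$$
This proves (9).

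It remains to construct the flow. Start with $\theta f$ on the arcs inside $Z$ and zero elsewhere. Since $f$ does not enter $Z$, every node of $Z$ now holds at least $\theta\Delta=t$, and its budget $m_v$ is at most $\kappa$. A root $u\in A$ holds $m_u+Kt$. So every root $u$ holds at least $m_u+t-\kappa$.

Now send $4\kappa$ to each non-root from its root along equality arcs. By (9), and because $t-\kappa-4(n-1)\kappa\ge\kappa$, every node $v$ then holds at least $m_v+\kappa\ge m_v+k_v\Delta'$. ∎

When there is no jump, the current pair remains feasible, because the budgets only decrease.

## 4 The Analysis

A *round* extends from one checkpoint to the next. We first show that the contractions are correct, and then that there are $O(n)$ rounds.

### 4.1 The Contracted Arcs

For positive budgets $w$ on the original nodes, let $p^w$ be the equilibrium prices of the original network. They exist and are unique by Lemmas 1 and 2. Let
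$$W_\Delta=\{w:\ m_v\le w_v\le m_v+2\Delta\ \text{ for all original nodes }v\}.$$

**Lemma 7.** *At every checkpoint the following holds.*

*(a) For every $w\in W_\Delta$, all arcs contracted so far are equality arcs of $p^w$.*

*(b) If $p'$ and $\Delta'$ belong to a later checkpoint and $v$ is not merged in between, then $p'_v/\Delta'\ge p_v/(2\Delta)$.*

*(c) If $\kappa=0$, then Part B returns an equilibrium of the normal instance.*

*Proof.* We prove (a) by induction. The sets $W_\Delta$ shrink over time. So just before a contraction step, every $p^w$ with $w\in W_\Delta$ induces an equilibrium of the current network, with budgets between $m_v$ and $m_v+2k_v\Delta$. The current pair is an equilibrium for the budgets $g$, which lie in the same range. The two budget vectors differ by at most $2n\Delta$ in the 1-norm. By Lemma 2(b), every arc with $f_e>2n\Delta$ is an equality arc of $p^w$.

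For (b), split $g_v-m_v$ evenly among the $k_v$ original nodes of $v$. By Lemma 5(a), this gives original budgets $w$ with $m+\Delta\le w\le m+2\Delta$. By (a) and uniqueness, $p$ is the vector induced by $p^w$. In the same way, $p'$ is induced by $p^{w'}$ for some $w'\ge m+\Delta'$. Since $\Delta'\le\Delta$, we have $w'\ge\frac{\Delta'}{2\Delta}w$. Now apply Lemma 2(a).

If $\kappa=0$, there are no small nodes, so all supplies are positive. Also $\kappa_0=0$, so the prices $m_v/a_v$ are valid by (7). With the zero flow, they are an equilibrium of the current network for the budgets $m$. By (a) and uniqueness, they are induced by $p^m$. Undoing the contractions therefore recovers $p^m$. A money flow with zero surpluses exists on its equality arcs, and a maximum flow computation finds one. ∎

### 4.2 The Number of Rounds

As in [5], the prices serve as a second measure of progress. Here they are measured relative to $\Delta$.**Lemma 8.** *There are at most $8n$ rounds.*

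*Proof.* Call a round *eventful* if it contracts an arc or reduces the number of small nodes. The number of small nodes never grows, so there are at most $2n$ eventful rounds.

Consider an uneventful round. Let $\kappa$ be its critical value, and let $p'$ and $\Delta'$ belong to its final checkpoint. Then $\kappa\ge N\Delta'$, and the network is the same at both ends of the round. By Lemma 5(b) and validity,
$$\frac{m_u+K\Delta'}{a_u}\ge p'_u\ge\Gamma(u,v)p'_v\ge\Gamma(u,v)\frac{m_v-K\Delta'}{a_v}$$
whenever $a_u,a_v>0$. Hence $\kappa_0\le K\Delta'<\kappa$. Every small node is still small, so its budget is less than $2K\Delta'<\kappa$. It follows that $\kappa=\tau_v$ for some $v\in A$ with $a_v<0$. We *charge* the round to such a node $v$.

Let $y$ be the node that Lemma 5(c) provides for $v$ at the final checkpoint. Then
$$|a_v|p'_v\ge\frac{|a_v|(m_y+\Delta')}{a_y\Gamma(y,v)}.$$
If $a_y\Gamma(y,v)\ge C|a_v|$, the right side is at least $\tau_v\ge\Delta'$. Otherwise it is at least $\Delta'/C$. By Lemma 7(b), we therefore have
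$$|a_v|p_v\ge\frac{\Delta}{2C} \tag{10}$$
at this checkpoint and all later ones, until $v$ is merged.

Let $j$ be the first round charged to $v$. Suppose that a round $i\ge j+2$ is also charged to $v$, and that round $i-1$ is uneventful. Let $(\bar p,\bar\Delta)$ and $(p,\Delta)$ belong to the starts of rounds $i-1$ and $i$. At the start of round $i$, the node $v$ is reached along equality arcs from a large node $u$. This node was already large at the start of round $i-1$. So (6) gives $p_u\ge\bar p_u/3$, and
$$p_v=\frac{p_u}{\Gamma(u,v)}\ge\frac{\bar p_u}{3\Gamma(u,v)}\ge\frac{\bar p_v}{3}.$$
By (10), we get $|a_v|p_v\ge\bar\Delta/(6C)\ge N\Delta/(6C)>K\Delta$. Since $a_v<0$, this contradicts Lemma 5(b).

Thus all but at most two of the rounds charged to $v$ directly follow an eventful round. Fewer than $2n$ nodes ever exist, if each merged node is counted as new. So there are at most $2n+2n+4n$ rounds. ∎

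## 5 The Decrease of the Surplus Vector

**Lemma 9.** *If $r$ and $r'$ are the surplus vectors before and after a phase, then*
$$\|r'\|^2\le\Big(1-\frac1{6n^2}\Big)\|r\|^2 .$$

*Proof.* Let $R=\max_vr_v$ and $D=\|r\|^2-\|r'\|^2$. Let $\tilde r$ be the surplus vector after the price adjustment and before balancing, and let $y\in S$ be a node with $\tilde r_y=0$.

Since $0\le\tilde r\le r$, we have $\|r\|^2-\|\tilde r\|^2\ge\|r-\tilde r\|^2$. The vector $r'$ is the point of least norm in a convex set that contains $\tilde r$. Hence $\|\tilde r\|^2-\|r'\|^2\ge\|\tilde r-r'\|^2$. With $d=r-r'$, we conclude that
$$D\ge r_y^2\qquad\text{and}\qquad D\ge\tfrac12\|d\|^2 .$$

There is a sequence $B_0,\dots,B_\ell$ of distinct blocks, where $B_0$ is the initial block and $y\in B_\ell$, with links $(v_i,u_i)$ from $B_{i-1}$ to $B_i$. The vector $r$ is constant on each block, and $r'_{v_i}\le r'_{u_i}$ by (5). Therefore
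$$R-r_y=\sum_{i=1}^{\ell}(r_{v_i}-r_{u_i})\le\sum_{i=1}^{\ell}(d_{v_i}-d_{u_i})\le|d|\le\sqrt n\,\|d\| .$$
The second inequality holds because a node occurs at most once as a tail and at most once as a head.

It follows that $R\le(1+\sqrt{2n})\sqrt D\le\sqrt{6nD}$. Finally, $\|r\|^2\le nR^2$. ∎

**Lemma 10.** *The algorithm performs $O(n^3\log n)$ phases.*

*Proof.* We show that each pass through the loop starts with $|r|\le n^{O(1)}\Delta$. For the first pass this is Lemma 4, and after a jump it is Lemma 6. In the remaining case, the previous parameter is at most $8nN\Delta$. The total surplus is at most $2n$ times that parameter, by Lemma 5(a).

By Lemma 9, we reach $\|r\|\le\Delta$ within $O(n^2\log n)$ phases. The claim now follows from Lemma 8. ∎

## 6 Balanced Flows in Forests

Duan, Garg, and Mehlhorn [5] compute balanced flows on bipartite forests with $O(n^2)$ operations. We need the same bound for arbitrary directed forests. The proof uses the decomposition method of [8, 4].

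**Lemma 11.** *A balanced flow on a forest can be computed with $O(n^2)$ operations.*

*Proof.* Consider one tree $T$ of the forest. Let $h_v=a_vp_v-w_v$, and let $\mu$ be the average of $h$ on $T$. A set of nodes of $T$ is *closed* if no arc of $T$ leaves it. Dynamic programming on $T$ finds a closed set $U$ that maximizes $\sum_{v\in U}(h_v-\mu)$ with $O(n)$ operations.

Suppose that the maximum is zero. Deleting an arc splits $T$ in two, and the side $X$ that contains the head is closed. Put the flow $\sum_{v\in X}(\mu-h_v)\ge0$ on this arc. Doing so for all arcs makes every surplus equal to $\mu$, so (5) holds.

Otherwise $U$ is a nonempty proper subset. Delete the arcs that enter $U$, and recurse on the resulting trees. We check (5) for the deleted arcs.

Let $X$ be the set of nodes in $U$ whose resulting surplus is less than $\mu$. By (5), no remaining arc enters $X$ and no flow leaves it. If $X$ were nonempty, $U\setminus X$ would be a closed set of larger value. Likewise, let $Y$ be the set of nodes outside $U$ with surplus above $\mu$. No remaining arc leaves $Y$ and no flow enters it. If $Y$ were nonempty, $U\cup Y$ would be a closed set of larger value. So every deleted arc $(v,u)$ has $r_v\le\mu\le r_u$.

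Each call either deletes an arc or finishes a tree, so there are $O(n)$ calls. ∎

**Theorem 1.** *The algorithm computes an equilibrium of a normal instance with $O(n^5\log n)$ arithmetic operations and comparisons.*

*Proof.* During a phase, we maintain $\max_{v\in S}\gamma_{vu}p_u/p_v$ for each $u\notin S$. Each of the at most $n$ events costs $O(n)$ operations, and so does each node that joins $S$. With Lemma 11, a phase costs $O(n^2)$ operations. The remaining work is $O(n^3)$ per round and in Part B. Lemmas 7, 8, and 10 complete the proof. ∎

## 7 Perturbation

We now allow zero budgets and unsolvable instances. We perturb the input into a normal instance, solve it, and undo the perturbation on the support forest of the solution. This follows the treatment of perturbed utilities in [5]. Input numbers are given as quotients of integers.

### 7.1 Undoing the Perturbation

Add a node $s$, with the arcs and the supply required of a normal instance, and let $n$ be the new number of nodes. Define budgets $w(M,\eta)$ by $w_s=M$ and $w_v=m_v+\eta$ for $v\ne s$.

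Let $P$ be the product of $\max(1,|c|)\cdot d$ over all gains, supplies (including $a_s$), and input budgets $c/d$. Set
$$H=(nP)^7,\qquad M=3H^2,\qquad\eta=\frac1{2H^2}.$$
These numbers have polynomial size and are computed with $O(n^2)$ operations.

Use Theorem 1 to compute an equilibrium for $w(M,\eta)$, and make its support a forest $F$. On each tree $T$ of $F$, including isolated nodes, choose integers $\pi_v\in[1,P^2]$ with $\pi_v=\gamma_{vu}\pi_u$ on the arcs of $T$. To obtain them, put $\pi=P$ at one node and propagate. Let $\alpha_T=\sum_{v\in T}a_v\pi_v$. This number is positive, because the holdings in $T$ are. Hence $1/P\le\alpha_T\le nP^3$.

For arbitrary $M'$ and $\eta'$, let $w=w(M',\eta')$ and define
$$p_v(M',\eta')=\frac{\pi_v\,w(T)}{\alpha_T}\qquad(v\in T).$$
Let $f(M',\eta')$ be the unique money flow on $F$, possibly negative, that makes all surpluses zero. At $(M,\eta)$, these formulas give the computed equilibrium.

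**Lemma 12.** *For all $M'\ge M$, the prices $p(M',0)$ are valid and $f(M',0)\ge0$.*

*Proof.* Each of the conditions $p_v-\gamma_{vu}p_u\ge0$ and $f_e\ge0$ has the form $c_0+c_1M'+c_2\eta'\ge0$. Every coefficient is an integer divided by $P\alpha_T$ or by $P\alpha_T\alpha_{T'}$, for trees $T$ and $T'$. So a nonzero coefficient has absolute value at least $1/(n^2P^7)\ge1/H$. The coefficients of the prices are at most $nP^4$. Hence all coefficients have absolute value at most $2n^2P^5\le H$.

The condition holds at $(M,\eta)$. If $c_1<0$, its left side there is at most $H-3H+H<0$, which is impossible. If $c_1>0$, then $c_0+c_1M'\ge-H+3H>0$. If $c_1=0$, then $c_0\ge-H\eta>-1/H$, and hence $c_0\ge0$. ∎

For $M'\ge M$, define a flow $x(M')$ as follows. On a tree with positive budget under $w(M',0)$, the prices $p(M',0)$ are positive, and we set $x_{vu}=f_{vu}(M',0)/p_v(M',0)$. On a tree with zero budget, the prices are zero. There we keep the flow of goods from the computed equilibrium, which leaves a positive amount at every node of the tree. By Lemma 12, $x(M')$ and $p(M',0)$ form an equilibrium for the budgets $w(M',0)$.

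**Lemma 13.** *The input is solvable if and only if $x(M)$ sends no flow out of $s$. In that case, deleting $s$ leaves an equilibrium of the input.*

*Proof.* If no flow leaves $s$, then deleting $s$ preserves all equilibrium conditions, and so the input is solvable.

Conversely, suppose that the input is solvable, and take an equilibrium of it. For all sufficiently large $M'$, setting $p_s=M'/a_s$ extends it to an equilibrium for $w(M',0)$ with $z_s=a_s$. By Lemma 1, $z_s(x(M'))=a_s$ for these $M'$. On the other hand, if $T$ is the tree of $s$, then
$$z_s(x(M'))=\frac{\alpha_T}{\pi_s}\cdot\frac{M'}{M'+m(T\setminus\{s\})}\qquad\text{for all }M'\ge M.$$
Hence $m(T\setminus\{s\})=0$, and the right side is constant. So $z_s(x(M))=a_s$, which means that no flow leaves $s$. ∎

### 7.2 The Size of the Numbers

**Lemma 14.** *All numbers occurring in the algorithm have size polynomial in the input size.*

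*Proof.* A gain in a contracted network is a product of distinct original gains and their inverses. A supply is a sum of original supplies times such products. Thus the data of all contracted networks have polynomial size, and so do $\Gamma$ and the finite critical values. Every value of $\Delta$ is either the initial value or a critical value, divided by a power of $N$ with exponent at most $8n$. So $\Delta$, $w^\Delta$, and $\theta$ have polynomial size. None of these bounds depends on the size of the current prices. We call such numbers *short*.

After a jump, each price is short or is a short multiple of one previous price. Next consider a phase, and let $y\in S$ be a node whose surplus reaches zero. Let $B$ be its block. The block is connected by equality arcs, so at the start of the phase
$$r_y=\frac{\sigma p_y-w(B)}{|B|}$$
for a short number $\sigma$. The new price of $y$ is $p_yw_y/(r_y+w_y)$. The final set $S$ is connected by equality arcs, so its new prices are short multiples of this one. All other prices are unchanged.

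In every case, a new price has the form $(c_1p+c_2)/(c_3p+c_4)$, where $p$ is a single previous price and the $c_i$ are short integers. Such a map increases the bit lengths of the numerator and the denominator by a polynomial *additive* term. There are $O(n^3\log n)$ phases and jumps, so the prices keep polynomial size.

When a link is added during a phase, the prices in $S$ are short multiples of the old price of the link's head. The flows at that moment are old flows times ratios of prices. A balanced flow is computed afresh from prices and budgets by sums and averages. Cancelling cycles and computing a maximum flow use only additions and subtractions. So all remaining numbers have polynomial size as well. ∎

Theorem 1 and Lemmas 13 and 14 give the main result.

**Theorem 2.** *There is a deterministic strongly polynomial algorithm that decides whether an instance of (1) with $n$ nodes is solvable. If it is, the algorithm computes an optimal flow and equilibrium prices exactly. It uses $O(n^5\log n)$ arithmetic operations and comparisons.*

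## 8 Markets and Bargaining Games

An arc $(v,u)$ with gain $\gamma$ and capacity $c$ can be removed by a standard transformation. Introduce a node $y$ with supply $c$ and budget zero, and lower $a_v$ by $c$. Add an arc $(y,v)$ of gain one and an arc $(y,u)$ of gain $\gamma$.

A flow of $x$ on the old arc corresponds to $x$ on $(y,u)$ and $c-x$ on $(y,v)$. Conversely, take a feasible flow of the new network and put $x_{yu}$ on the old arc. This respects the capacity and leaves at least as much at every old node. So Theorem 2 holds for networks with capacities, if $n$ also counts the capacitated arcs.

In the applications there is one unit of each good $j$. It is represented by a node with supply one and budget zero. Agent $i$ has a weight $m_i>0$.

**Corollary 1.** *Let agent $i$ have linear utility $\sum_ju_{ij}x_{ij}$ and fallback utility $d_i$. We can decide whether all agents can do strictly better than their fallbacks and, if so, compute the weighted Nash bargaining solution. This takes $O(n^5\log n)$ operations and is strongly polynomial, where $n$ is the number of agents and goods.*

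*Proof.* Represent agent $i$ by a node with supply $-d_i$ and budget $m_i$. Add an arc of gain $u_{ij}$ from each good $j$ with $u_{ij}>0$. Then $z_i$ is the gain of $i$ over the fallback. ∎

In a Fisher market with utility limits, buyer $i$ has money $m_i$ and utility $\min(c_i,\sum_ju_{ij}x_{ij})$, where $c_i>0$ and some $u_{ij}$ is positive. In a *thrifty and modest equilibrium* [1, 2], no good is oversold and all goods of positive price are sold out. Each buyer purchases only goods of minimum price per unit of utility, and exceeds neither $m_i$ nor $c_i$. Each buyer also spends $m_i$ or reaches $c_i$.

**Corollary 2.** *A thrifty and modest equilibrium can be computed in strongly polynomial time with $O(n^5\log n)$ operations, where $n$ is the number of buyers and goods.*

*Proof.* Represent buyer $i$ by two nodes. Node $i$ has supply $c_i$ and budget $m_i$. Node $i'$ has supply $-c_i$ and budget zero. There is an arc $(i,i')$ of gain one, and an arc $(j,i')$ of gain $u_{ij}$ whenever $u_{ij}>0$. This instance is solvable. Take an equilibrium, and let $x_{ij}$ be the flow on $(j,i')$.

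Every good bought by $i$ costs $p_{i'}$ per unit of utility, and no good costs less. Also $p_{i'}\le p_i=m_i/z_i$. If $(i,i')$ carries flow, then $p_{i'}=p_i>0$, so $z_{i'}=0$. The buyer then has utility $z_i<c_i$ and spends $p_iz_i=m_i$.

Otherwise $z_i=c_i$, and the bundle is worth at least $c_i$. If $p_{i'}>0$, it is worth exactly $c_i$ and costs $p_{i'}c_i\le m_i$. If $p_{i'}=0$, it consists of free goods, and we scale it down until it is worth $c_i$. The conditions on the goods follow from $z_j\ge0$ and $p_jz_j=0$. ∎

**Corollary 3.** *Let agent $i$ have utility $U_i=\min(c_i,\sum_j\varphi_{ij}(x_{ij}))$ and fallback utility $d_i$. Suppose that each $\varphi_{ij}$ is nondecreasing, concave, and piecewise linear on $[0,1]$, with $\varphi_{ij}(0)=0$. We can decide whether some allocation has $U_i>d_i$ for all $i$ and, if so, find one that maximizes $\prod_i(U_i-d_i)^{m_i}$. This takes $O(n^5\log n)$ operations and is strongly polynomial, where $n$ is the number of agents, goods, and linear pieces.*

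*Proof.* Use the nodes of Corollary 2, with supply $c_i-d_i$ at node $i$. Represent each piece of $\varphi_{ij}$ of positive slope by an arc $(j,i')$. Its gain is the slope of the piece and its capacity is the length. By concavity, it is optimal to fill these arcs in order. So the largest value of $z_i$ compatible with a given allocation is $U_i-d_i$. ∎

With zero fallbacks and no binding limits, Corollary 3 solves the convex program of Goel and Vazirani [10] for piecewise-linear utilities.
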